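\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Member}{\textsc{Member}}
\newcommand{\Move}{\textsc{Move}}
\newcommand{\Loss}{\mathrm{Loss}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1.}}

\title{Small-Space Computation of Maximal Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a Maximal Independent Set (MIS) of any $n$-vertex graph in polynomial time and $O(\log^2 n)$ bits of space. Almost all of this space holds a seed. Given read-only access to $O(\log^2 n)$ random bits, the algorithm needs only $O(\log n)$ bits of workspace, never outputs a wrong answer, and succeeds with high probability. The previous deterministic bound for general graphs, dating from 1986, was $O(\log^2 n)$ space with $n^{O(\log n)}$ time. Our results place MIS in $\mathsf{SC}^2$ and in nonuniform logspace. In particular, Luby's question of whether MIS is hard for $\mathsf{NL}$ has a negative answer unless $\mathsf{NL}\subseteq \mathsf{L}/\mathrm{poly}$.
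\end{abstract}

\section{Introduction and Related Work}
The greedy algorithm for Maximal Independent Set (MIS) is fast, but it remembers one bit per vertex. When the graph is stored in read-only memory and the writable memory is tiny, even this is too much. The algorithm must then recompute its earlier decisions whenever it needs them, and the recomputations are nested inside one another. This paper shows how to organize them so that the entire nest occupies no more space than a constant number of vertex names. We begin with the model and what is known in it.

\subsection{Background: Prior Work and Model}
Earlier work falls into two categories. The first has small space bounds for all graphs, but no polynomial time bound. The second has polynomial time, but restricts the graph, weakens the output, or relies on randomness.

\paragraph{Space-Bounded Computation} The input graph is on a read-only tape and the output goes to a write-only tape. Space is the number of bits on the work tape. We write $n$ for the number of vertices and $\Delta$ for the maximum degree. The class $\mathsf{SC}^2$ consists of the problems solvable by one deterministic algorithm in polynomial time and $O(\log^2 n)$ space; we use class names for search problems as well. A machine with a \emph{seed} has a second read-only tape, which it may reread freely and which is not counted as workspace. Random seeds give the multiple-access model of randomized logspace~\cite{Nis93}.

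\paragraph{Category I (Simulating Parallel Algorithms)} The lexicographically first MIS is $\mathsf{P}$-complete~\cite{Coo85}, but Karp and Wigderson~\cite{KW85} showed that some MIS can be found in $\mathsf{NC}$. Luby~\cite{Lub86} and Alon, Babai, and Itai~\cite{ABI86} gave algorithms with $O(\log n)$ rounds, and Luby's derandomization puts the problem in $\mathsf{NC}^2$. Borodin's simulation of depth by space~\cite{Bor77} then gives $O(\log^2 n)$ space and $n^{O(\log n)}$ time. To our knowledge, this has remained the best published space bound for MIS in general graphs. Luby also asked whether the problem can be shown hard for a class such as $\mathsf{NL}$. Such hardness would explain the $\log^2 n$ bound, since that is also the best bound known for $\mathsf{NL}$.

\paragraph{Category II (Polynomial Time)} Datta, Kulkarni, and Mukherjee~\cite{DKM16} approximate maximum matching in logspace on bounded-degree and certain other sparse graphs. Biswas, Raman, and Saurabh~\cite{BRS21} note that simulating parallel algorithms need not give polynomial time. They compute an MIS in $O(\Delta\log n)$ space and $n^{O(\Delta)}$ time, which is polynomial for constant $\Delta$. For vertex cover in general graphs, where an MIS algorithm would give ratio $2$, their polynomial-time algorithm has ratio $O(n^{\gamma}/\gamma)$ for a constant $\gamma>0$. Kapralov, Mitrovi\'c, Norouzi-Fard, and Tardos~\cite{KMNT20} estimate the size of a maximum matching within a constant factor, using randomness and $O(\log^2 n)$ space.

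Local computation algorithms (LCAs)~\cite{RTVX11,ARVX12} are also relevant. The recursive MIS procedures of Yoshida, Yamamoto, and Ito~\cite{YYI09} and of Ghaffari~\cite{Gha22} explore only polynomially many vertices. We regard polynomial time with polylogarithmic workspace, \emph{given a long rereadable random tape}, as implicit in this line of work. However, these procedures are randomized, and a depth-first execution stores a vertex name at every level of the recursion. The following question has thus remained open.

\begin{center}
\begin{minipage}{0.8\textwidth}
\emph{Can an MIS be computed deterministically in polynomial time and polylogarithmic space? With the help of randomness or advice, is logarithmic space enough?}
\end{minipage}
\end{center}

\paragraph{Side Remark} The general derandomization theorems for logspace do not answer this question. Nisan's simulation in $\mathsf{SC}^2$~\cite{Nis94} and the recently announced equality $\mathsf{L}=\mathsf{BPL}$~\cite{Ope26} concern machines that read each random bit once. Cheng and Wu~\cite{CW26} extend the former to a constant number of reads. A recomputation of an earlier round has to see the same coins as before, and this may happen polynomially many times.

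\subsection{Our Contribution}
We answer both parts of the question affirmatively, with one algorithm.

\begin{theorem}\label{thm:det}
There is a deterministic algorithm that computes an MIS of any $n$-vertex graph in $\poly(n)$ time and $O(\log^2 n)$ space.
\end{theorem}

\begin{theorem}\label{thm:seed}
For every integer $c\ge1$ there is an algorithm that, given an $n$-vertex graph and a read-only seed of $O(\log^2 n)$ bits, runs in $O(\log n)$ space and $\poly(n)$ time, and either outputs an MIS or reports failure. For every graph, it reports failure on at most an $n^{-c}$ fraction of the seeds.
\end{theorem}

We do not obtain an unconditional deterministic logspace algorithm; that remains open. Theorem~\ref{thm:seed} shows that the only remaining obstacle is derandomization.

\begin{corollary}\label{cor:classes}
\begin{enumerate}
\item[(a)] An MIS can be computed in logspace with polynomial advice that depends only on $n$.
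\item[(b)] If directed reachability reduces in logspace to finding an arbitrary MIS, then $\mathsf{NL}\subseteq\mathsf{L}/\mathrm{poly}$.
\item[(c)] Suppose that, for some $\gamma>0$, a language in $\mathsf{DSPACE}(O(m))$ needs circuits of size $2^{\gamma m}$ for all large input lengths $m$. Then an MIS can be computed in deterministic logspace.
\end{enumerate}
\end{corollary}

The usual reductions carry the two theorems over to other problems.

\begin{corollary}\label{cor:apps}
The bounds of Theorems~\ref{thm:det} and~\ref{thm:seed} also hold for $(\deg+1)$-list coloring, maximal matching, $2$-approximate vertex cover, $d$-approximate $d$-hitting set for constant $d$, and $(1-\gamma)$-approximate maximum matching for constant $\gamma>0$.
\end{corollary}

The hidden constants, including the degree of the polynomial running time, are very large. We chose them to keep the inequalities easy to check.

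\subsection{A High-Level Outline of Our Method}
Our starting point is the main idea of Ghaffari's LCA~\cite{Gha22}, which builds on the sparsification of Ghaffari and Uitto~\cite{GU19}. All random marks are fixed in advance, and the candidates for each round are filtered gradually as that round approaches. As a result, a vertex consults $2^{O(k)}$ neighbors only about information that is $\Omega(k)$ rounds old. Along any chain of dependencies, these branching factors multiply to $2^{O(T)}$, where $T$ is the number of rounds.

We read the exponent as a number of bits. Choosing among $2^{O(k)}$ neighbors takes $O(k)$ bits, so a whole chain of dependencies has a description of $O(T)$ bits. We would like this description to serve as the recursion stack, with only one vertex name stored at any time. This requires three further ingredients.

First, after stepping from $v$ to a neighbor $w$ and forgetting $v$, we must be able to return. So $w$ must be consulted by few vertices, and $v$ must have a short index among them. Our filter bounds the degrees on both sides by counting walks of length two. Second, these indices must themselves be computed within the stack budget. We obtain the indices at scale $k$ from those at scale $2k$, which depend on older information. Third, the filter must still make progress when each round has only $O(\log n)$ random bits. For this we give up the adaptive marking probabilities of~\cite{Gha22}. Every round marks vertices at all rates $2^{-j}$ at once, and we measure progress by the sum of the fourth powers of the remaining degrees. The analysis then needs only first moments and $3$-wise independence.

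Several tools are borrowed. Stepping along an edge while learning the index of the way back is the rotation map of Reingold, Vadhan, and Wigderson~\cite{RVW02}. Evaluating rotation maps recursively on a shared vertex register comes from Reingold~\cite{Rei08}; see also~\cite{RV05}. Searching a small sample space in each round follows Luby~\cite{Lub86}, and storing the chosen seeds one after another follows Nisan~\cite{Nis94}. Limits on how many others may consult a vertex also arise in the exclusive-read parallel algorithm of Ghaffari and Haeupler~\cite{GH21} and in the in-n-out LCAs of Azarmehr, Behnezhad, Ghafari, and Rubinfeld~\cite{ABGR25}.

\subsection{Preliminaries}
\paragraph{Space-Bounded Machines} We use two standard facts. A deterministic machine that halts and uses $O(\log n)$ workspace, with read-only tapes of polynomial length, runs in polynomial time. Also, a constant number of polynomial-time algorithms that use $s\ge\log n$ space can be composed in polynomial time and $O(s)$ space, by recomputing each intermediate bit on demand.

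\paragraph{Limited Independence} A uniformly random polynomial of degree at most $2$ over $\mathbb{F}_{2^m}$ takes independent uniform values at any three distinct points. The field can be constructed by exhaustive search, and the polynomial evaluated, in $O(m)$ space.

\paragraph{Notations} Logarithms are in base $2$, and $[a]=\{1,\dots,a\}$. The graph is $G=(V,E)$ with $V=[n]$ and $n\ge2$. We write $N[v]$ for the set consisting of $v$ and its neighbors, and $N[U]=\bigcup_{v\in U}N[v]$.

\section{The Algorithm}
Section~\ref{sec:process} defines a process that builds an independent set in $O(\log n)$ rounds, and Section~\ref{sec:obs} records its deterministic properties. Section~\ref{sec:sim} uses these to simulate the process in logarithmic space. Section~\ref{sec:analysis} shows that the set is likely to be maximal. Section~\ref{sec:complete} removes the randomness and proves the results stated above.

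\subsection{The Round-Based Algorithm}\label{sec:process}
\paragraph{General Outline} Fix an integer $c\ge1$, and set
\[
\eps=2^{-27},\qquad J=\lceil\log n\rceil+27,\qquad T=8(c+6)\lceil\log n\rceil/\eps .
\]
A \emph{scale} is a number in $\{1,2,4,\dots\}$. Let $K$ be the least scale with $K\ge2(T+J)$. Thus $J$, $T$ and $K$ are all $O(\log n)$.

The process has $T$ \emph{rounds}, each with $J$ \emph{lanes}. A \emph{slot} is a pair $x=(t,j)\in[T]\times[J]$. Each slot starts with a random set of marked vertices, which is filtered at the scales $K/2,K/4,\dots,1$. The vertices that survive all the filters join the independent set.

\paragraph{Marking process} Round $t$ has a seed $\sigma_t$ of $6J$ bits, which describes a polynomial $\rho_t$ of degree at most $2$ over $\mathbb{F}_{2^{2J}}$. Identify $V\times[J]$ with a subset of this field. The set of vertices \emph{marked} in slot $(t,j)$ is
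\[
R(t,j)=\{v\in V:\text{ the first $j$ bits of $\rho_t(v,j)$ are zero}\}.
\]
For uniform $\sigma_t$, the event $v\in R(t,j)$ has probability $2^{-j}$, and these events are $3$-wise independent over the pairs $(v,j)$.

\paragraph{Settled slots and rivals} For slots $x=(t,j)$ and $y=(s,i)$, let $\dist(x,y)=|t-s|+|j-i|$. This is always less than $K/2$. We say that
\begin{itemize}
\item $y$ is \emph{settled} for $x$ if $s<t$ and $t-s\ge2(i-j)$;
\item $y$ is a \emph{rival} of $x$ if $0\le t-s<2(i-j)$.
\end{itemize}
Every slot of an earlier round is exactly one of the two. A slot of the same round is a rival precisely when $i>j$.

\paragraph{Intuitive discussion} A vertex marked in $x$ can afford to learn the final outcome of a settled slot. It cannot afford this for a rival, so it withdraws whenever a neighbor is still a candidate there. This costs little, because the marking rate of a rival is smaller by a factor exponential in its distance from $x$.

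\medskip
\begin{mdframed}
\textbf{The filtering process.} For each slot $x=(t,j)$ and scale $k$ we define a set $P_k(x)$ of \emph{candidates}. If $k\ge K$, then $P_k(x)=R(x)$. If $k<K$, then $P_k(x)$ consists of the vertices $v\in P_{2k}(x)$ that pass the following tests.
\begin{itemize}
\item \textbf{Test 1 (crowding).} For every slot $y$ of round at most $t$ with $\dist(x,y)\le k/32$, including $y=x$, there are at most $2^{k-1}$ pairs $(w,u)$ with
\[
w\in N[v]\cap P_{2k}(y)\qquad\text{and}\qquad u\in N[w]\cap P_{2k}(x).
\]
\item \textbf{Test 2 (settled slots).} For every $y$ that is settled for $x$ and has $k/2\le\dist(x,y)<k$, the set $N[v]\cap P_1(y)$ is empty.
\item \textbf{Test 3 (rivals).} For every rival $y$ of $x$ with $k/2\le\dist(x,y)<k$, the set $N[v]\cap P_{32k}(y)$ is empty.
\end{itemize}
Let $I_t$ be the union of the sets $P_1(x)$ over all slots $x$ of round at most $t$. The vertices \emph{alive} after round $t$ are $A_t=V\setminus N[I_t]$. For $t\le0$, let $A_t=V$.
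\end{mdframed}
\medskip

The definition of $P_k(x)$ refers only to earlier rounds, and to larger scales in the same round. So it is well founded, and everything in round $t$ is determined by $\sigma_1,\dots,\sigma_t$. Note that $P_1(x)\subseteq P_2(x)\subseteq\dots\subseteq R(x)$ and $A_0\supseteq A_1\supseteq\dots\supseteq A_T$.

\subsection{Observations regarding the candidate sets}\label{sec:obs}
The three claims here hold for every choice of seeds. The first says that candidates were alive recently, and the second that the output is independent. The third bounds the degrees between nearby slots, in both directions.

\begin{claim}\label{clm:alive}
For every slot $x$ of round $t$ and every scale $k$, we have $P_{2k}(x)\subseteq A_{t-k}$.
\end{claim}
\begin{proof}
Let $v\in P_{2k}(x)$ and let $y$ be a slot of round at most $t-k$. Choose the scale $k'$ with $k'/2\le\dist(x,y)<k'$. Since $k\le\dist(x,y)<K/2$, we have $2k\le k'<K$. Hence $v\in P_{k'}(x)$, and $v$ passed Test 2 or Test 3 for $y$. As $P_1(y)\subseteq P_{32k'}(y)$, either test gives $N[v]\cap P_1(y)=\emptyset$.
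\end{proof}

\begin{claim}\label{clm:indep}
The set $I_T$ is independent. Consequently, it is an MIS if and only if $A_T=\emptyset$.
\end{claim}
\begin{proof}
Suppose that $v\in P_1(x)$ and $w\in P_1(y)$ are adjacent. By symmetry, assume that the round of $y$ is at most the round $t$ of $x$. It cannot be smaller, since $v\in P_2(x)\subseteq A_{t-1}$ by Claim~\ref{clm:alive}. If the rounds agree and the lanes differ, assume by symmetry that $y$ is a rival of $x$. Then $v$ fails Test 3 at the scale $k<K$ with $k/2\le\dist(x,y)<k$. Finally, if $x=y$, the pairs $(v,v)$ and $(w,v)$ make $v$ fail Test 1 at scale $1$.
\end{proof}

\begin{claim}\label{clm:degree}
Let $x,y$ be slots, in either order of rounds, with $\dist(x,y)\le k/32$. If $v\in P_k(x)$, then $|N[v]\cap P_k(y)|\le2^k$.
\end{claim}
\begin{proof}
If $k\ge K$, then $n\le 2^k$. So let $k<K$. Suppose first that the round of $y$ is at most that of $x$. Each $w\in N[v]\cap P_k(y)$ gives a pair $(w,v)$ counted in Test 1 for $v$, so there are at most $2^{k-1}$ such vertices $w$.

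Otherwise, assume that $N[v]\cap P_k(y)$ is nonempty and take a vertex $w_0$ in it. As a member of $P_k(y)$, this vertex passed Test 1 for the slot $x$. That test counted the pair $(v,w)$ for every $w\in N[v]\cap P_k(y)$, and the same bound follows.
\end{proof}

\subsection{Logspace Simulation}\label{sec:sim}
\paragraph{Intuitive discussion of the naive simulation} To evaluate Test 2 directly, we would store $v$, loop over all $w\in N[v]$, and ask recursively whether $w\in P_1(y)$. Every level of the recursion would then hold $\log n$ bits, which is too much for a recursion of logarithmic depth.

\paragraph{Remedy} We keep the current vertex and slot in one global register. A suspended call remembers only relative information: an offset between two slots, and positions in lists of candidate neighbors. By Claim~\ref{clm:degree}, this takes $O(k)$ bits at scale $k$. We pay for these bits by showing that every recursive call lowers a certain rank by $\Omega(k)$.

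\begin{lemma}\label{lem:sim}
Given read-only access to $G$ and $\sigma_1,\dots,\sigma_t$, a vertex $v$, and a slot $x$ of round $t$, one can decide whether $v\in P_1(x)$ in $O(\log n)$ space and $\poly(n)$ time.
\end{lemma}
\begin{proof}
The global register, called the \emph{cursor}, holds a pair $(v,x)$. Let $\Lambda_k(v,y)$ be the list of the vertices of $N[v]\cap P_k(y)$ in increasing order. We implement two procedures, specified for a cursor that initially holds $(v,x)$.
\begin{itemize}
\item $\Member(k)$ reports whether $v\in P_k(x)$ and leaves the cursor as it found it.
\item $\Move(k,\delta,a)$ takes an offset $\delta\in\mathbb{Z}^2$ and a position $a\in[2^k]$. The call is \emph{legal} if $y=x+\delta$ is a slot, $\dist(x,y)\le k/32$, and $v\in P_k(x)$. If $\Lambda_k(v,y)$ has fewer than $a$ entries, it returns $\bot$ and leaves the cursor as it found it. Otherwise, let $w$ be the $a$-th entry. The call sets the cursor to $(w,y)$ and returns the position $b$ of $v$ in $\Lambda_k(w,x)$.
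\end{itemize}
After a successful move, Claim~\ref{clm:degree} gives $b\le2^k$. The call $\Move(k,-\delta,b)$ is then legal and restores the cursor to $(v,x)$. We can therefore \emph{scan} the list $\Lambda_k(v,y)$ as follows. For $a=1,\dots,2^k$, stopping at the first $\bot$, we move to the $a$-th entry, run a computation that preserves the cursor, and move back. By Claim~\ref{clm:degree}, the scan reaches every entry. It stores only $\delta$, $a$ and $b$.

If $k\ge K$, both procedures are computed directly from $G$ and the seeds, with $O(\log n)$ bits of scratch space and no recursive calls. Assume now that $k<K$.

\paragraph{Implementing $\Move(k,\delta,a)$} Since $P_k(x)\subseteq P_{2k}(x)$, we may scan $\Lambda_{2k}(v,y)$. We do so, calling $\Member(k)$ at each entry and counting the positive answers. If there are fewer than $a$, we return $\bot$. Otherwise we stop at the $a$-th positive entry $w$, without moving back. The last move has returned the position $b'$ of $v$ in $\Lambda_{2k}(w,x)$. We now scan the first $b'$ entries of $\Lambda_{2k}(w,x)$, again calling $\Member(k)$ at each. The number of positive answers is the position of $v$ in $\Lambda_k(w,x)$, and we return it.

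\paragraph{Implementing $\Member(k)$} We call $\Member(2k)$ and reject if it rejects. From here on, $v\in P_{2k}(x)\subseteq P_{32k}(x)$, so the scans below are legal. For each test we loop over the relevant offsets $\delta$, reading $x$ from the cursor to check that $y=x+\delta$ is a slot.
\begin{itemize}
\item For Test 1, we scan $\Lambda_{2k}(v,y)$, and at each entry $w$ we scan $\Lambda_{2k}(w,x)$, counting the pairs. The count is at most $2^{4k}$.
\item For Test 2, we scan $\Lambda_{32k}(v,y)$ and call $\Member(1)$ at each entry. This suffices because $P_1(y)\subseteq P_{32k}(y)$.
\item For Test 3, we scan $\Lambda_{32k}(v,y)$ to see whether it is empty.
\end{itemize}
Every scan is completed before we return, so the cursor is restored. No call visits a slot whose round is later than that of the initial slot.

\paragraph{Bounding the stack} A suspended call of scale $k<K$ stores a program counter, the scale $k$, an offset of length at most $k$, and a constant number of integers of $O(k)$ bits. Its frame therefore has $O(k)$ bits, including delimiters.

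Define the \emph{height} of a slot by $h(t,j)=t+j$. If $y=(s,i)$ is settled for $x=(t,j)$, then
\begin{equation}\label{eq:height}
h(x)-h(y)=(t-s)-(i-j)\ge\dist(x,y)/3 .
\end{equation}
Indeed, for $i\le j$ the left side equals $\dist(x,y)$, and for $i>j$ the inequality is equivalent to $t-s\ge2(i-j)$. Assign the \emph{rank}
\[
8h(x)-k\ \text{ to $\Member(k)$ at slot $x$},\qquad 8\max\{h(x),h(y)\}-\tfrac34k\ \text{ to $\Move(k,\cdot,\cdot)$ between $x$ and $y$}.
\]
The table lists all recursive calls, with a lower bound on the drop in rank. It uses $|h(x)-h(y)|\le\dist(x,y)$ and, in the last row, inequality~\eqref{eq:height}.
\begin{center}
\begin{tabular}{lll}
Caller & Callee & Drop in rank\\\hline
$\Move$ of scale $k$ & $\Move$ of scale $2k$, same two slots & $3k/4$\\
$\Move$ of scale $k$ & $\Member(k)$ at one of the two slots & $k/4$\\
$\Member(k)$ & $\Member(2k)$ at the same slot & $k$\\
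$\Member(k)$ & $\Move$ of scale $2k$, distance $\le k/32$ & $3k/2-k/4-k=k/4$\\
$\Member(k)$ & $\Move$ of scale $32k$, distance $<k$ & $24k-8k-k=15k$\\
$\Member(k)$ & $\Member(1)$, settled slot at distance $\ge k/2$ & $4k/3-k=k/3$
\end{tabular}
\end{center}
Thus a caller of scale $k$ always lowers the rank by at least $k/4$. No scale exceeds $16K$, and $0\le 8h\le4K$, so all ranks lie in $[-16K,4K]$. Induction on the rank now shows that both procedures terminate and meet their specifications. Moreover, the scales of the suspended calls sum to at most $80K$ at any moment. Their frames take $O(K)$ bits in total, and the active call, the cursor and the scratch space take $O(\log n)$ more. The time is polynomial because the machine halts in logarithmic space.
\end{proof}

\begin{corollary}\label{cor:sim}
Given $G$ and $\sigma_1,\dots,\sigma_t$, membership in $I_r$ and in $A_r$ for any $r\le t$ can be decided in $O(\log n)$ space and $\poly(n)$ time.
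\end{corollary}
\begin{proof}
Loop over all slots of round at most $r$ and, for $A_r$, over the closed neighborhood of the vertex. Apply Lemma~\ref{lem:sim} to each pair.
\end{proof}

\subsection{Analysis of the Round-Based Algorithm}\label{sec:analysis}
\paragraph{Intuitive Discussion} An alive vertex of degree $d$ looks to the lane whose rate is about $\eps/d$. With probability $\Omega(\eps)$, that lane marks an alive vertex in its closed neighborhood. The mark can be lost only through a second mark nearby, so losses are of order $\eps^2$. The tests use old information, so we must bound the losses in terms of older and larger graphs. The weight of an old graph decays exponentially with its age, which makes this affordable. Some losses are caused by marks of earlier rounds, and we record those in advance as a debt.

\subsubsection{Terminology and Loss Classification}
For $z\in A_r$, let $d_r(z)=|N[z]\cap A_r|\ge1$. Set $\theta=1-2^{-8}$, and define for all integers $r\le T$
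\[
\Phi_r=\sum_{z\in A_r}d_r(z)^4,\qquad H_r=\sum_{\ell\ge1}\theta^{\ell}\,\Phi_{r-\ell}.
\]
Then $\Phi_0\le n^5$, $H_0=255\,\Phi_0$, and $H_r=\theta(\Phi_{r-1}+H_{r-1})$. A \emph{walk in $A_r$} is a triple $(z,v,w)$ of vertices of $A_r$, not necessarily distinct, with $v\in N[z]$ and $w\in N[v]$. We write $\E_t$ and $\Pr_t$ for expectation and probability over a uniform $\sigma_t$, with $\sigma_1,\dots,\sigma_{t-1}$ fixed arbitrarily.

Consider a round $t$, and abbreviate $d=d_{t-1}$. For $z\in A_{t-1}$, let $j_z=\lceil\log(d(z)/\eps)\rceil\in[J]$, let $q_z=2^{-j_z}$, and let $x_z=(t,j_z)$. These do not depend on $\sigma_t$, and
\begin{equation}\label{eq:lane}
\eps/2<q_z\,d(z)\le\eps .
\end{equation}
A \emph{proposal for $z$} is a vertex $v\in N[z]\cap A_{t-1}\cap R(x_z)$. It is \emph{lost} if $v\notin P_1(x_z)$. In that case $v\in P_{2k}(x_z)\setminus P_k(x_z)$ for some scale $k<K$. Since $v\in A_{t-1}$, it cannot fail Test 2. So it has at least one of the following types.
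\begin{itemize}
\item \textbf{Type 1:} it fails Test 1 for the slot $y=x_z$.
\item \textbf{Type 2:} it fails Test 1 for a slot $y\ne x_z$.
\item \textbf{Type 3:} it fails Test 3.
\end{itemize}
For $a\in\{1,2,3\}$, let $\Loss_a$ be the sum over $z\in A_{t-1}$ of $d(z)^4$ times the number of lost proposals for $z$ of type $a$.

To account for types 2 and 3, take a round $s$, an integer $\lambda$, and an integer $\ell\ge1$. Writing $D=d_{s-\ell}$, define the \emph{load}
\[
L_s(\lambda,\ell)=\sum_{\substack{(z,v,w)\\ \text{walk in }A_{s-\ell}}}\ \ \sum_{\substack{j:\ j,\,j+\lambda\in[J]\\ \eps2^j<2D(z)}}\eps^4\big(8^j+4^jD(w)\big)\cdot\one[w\in R(s,j+\lambda)] .
\]
The \emph{debt of round $s$} and the \emph{total debt} are
\[
B_s=\sum_{\text{scales }k<K}\ \sum_{|\lambda|\le k/32}2^{1-k}\theta^{-k}L_s(\lambda,k)+\sum_{\lambda=1}^{J}\theta^{-2\lambda}L_s(\lambda,96\lambda),
\qquad S_t=\sum_{s=1}^{t}\theta^{t-s}B_s .
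\]
Note that $B_s$ depends only on $\sigma_1,\dots,\sigma_s$. Also, $S_0=0$ and $S_t=\theta S_{t-1}+B_t$.

\subsubsection{Key Lemmas}
\begin{claim}\label{clm:walks}
Let $D=d_r$. Summing over all walks $(z,v,w)$ in $A_r$, we have
\[
\sum D(z)D(w)\le\sum D(z)^2\le\Phi_r .
\]
\end{claim}
\begin{proof}
The first inequality follows from $D(z)D(w)\le(D(z)^2+D(w)^2)/2$ and reversal of walks. For the second, sum over $w$ first. With $(z,v)$ ranging over the pairs in $A_r$ with $v\in N[z]$, this gives
\[
\sum_{(z,v)}D(z)^2D(v)\le\sum_{(z,v)}\frac{2D(z)^3+D(v)^3}{3}=\sum_{z\in A_r}D(z)^4 .\qedhere
\]
\end{proof}

\begin{claim}\label{clm:gain}
$\E_t[\Phi_t]\le(1-\eps/4)\,\Phi_{t-1}+\E_t[\Loss_1+\Loss_2+\Loss_3]$.
\end{claim}
\begin{proof}
Let $z\in A_{t-1}$ have $X$ proposals, of which $Y$ are lost. If $X>Y$, then $z\notin A_t$. Since $X-\binom X2\le1$ for every integer $X\ge0$, it follows that
\[
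\one[z\notin A_t]\ge X-\tbinom X2-Y .
\]
By pairwise independence and~\eqref{eq:lane},
\[
\E_t\big[X-\tbinom X2\big]\ge q_zd(z)-(q_zd(z))^2/2\ge\eps/4.
\]
Hence $\Pr_t[z\in A_t]\le1-\eps/4+\E_t[Y]$. Multiply by $d(z)^4$, sum over $z$, and use $d_t(z)\le d(z)$ for $z\in A_t$.
\end{proof}

\begin{claim}\label{clm:own}
$\E_t[\Loss_1]\le8\eps^2H_t$.
\end{claim}
\begin{proof}
Fix a scale $k<K$ and let $D=d_{t-k}$. Suppose that a proposal $v$ for $z$ fails Test 1 at scale $k$ for the slot $x_z$. By Claim~\ref{clm:alive}, there are then at least $2^{k-1}$ pairs $(w,u)\ne(v,v)$ such that $(v,w,u)$ is a walk in $A_{t-k}$ and $v,w,u\in R(x_z)$.

For fixed $v$, at most $3D(v)$ walks $(v,w,u)$ in $A_{t-k}$ have exactly two distinct vertices. Each is fully marked with probability $q_z^2$. At most $\sum_{w\in N[v]\cap A_{t-k}}D(w)$ such walks have three distinct vertices. Each of these is fully marked with probability $q_z^3$. By Markov's inequality, the expected contribution of scale $k$ to $\Loss_1$ is at most
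\[
2^{1-k}\sum_{\substack{(z,v,w)\text{ walk in }A_{t-k}\\ z\in A_{t-1}}}d(z)^4\big(3q_z^2+q_z^3D(w)\big)
\le2^{1-k}\sum_{(z,v,w)\text{ walk in }A_{t-k}}\big(3\eps^2D(z)^2+\eps^3D(z)D(w)\big).
\]
Here we used~\eqref{eq:lane} and $d(z)\le D(z)$. By Claim~\ref{clm:walks}, this is at most $8\eps^22^{-k}\Phi_{t-k}\le8\eps^2\theta^k\Phi_{t-k}$. Summing over $k$ proves the claim.
\end{proof}

\begin{claim}\label{clm:other}
$\E_t[\Loss_2+\Loss_3]\le\E_t[S_t]$.
\end{claim}
\begin{proof}
Fix $s\in[t]$, an integer $\lambda$ with $(s,\lambda)\ne(t,0)$, and $\ell\ge1$. Let $D=d_{s-\ell}$, and note that $A_{t-1}\subseteq A_{s-\ell}$. For $z\in A_{t-1}$, put $y_z=(s,j_z+\lambda)$. Let $M_z(s,\lambda,\ell)$ count the walks $(v,w,u)$ in $A_{s-\ell}$ such that $v$ is a proposal for $z$, $w\in R(y_z)$, and $u\in R(x_z)$. If $y_z$ is not a slot, let this count be $0$. We first show that
\begin{equation}\label{eq:load}
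\E_t\Big[\sum_{z\in A_{t-1}}d(z)^4M_z(s,\lambda,\ell)\Big]\le\E_t[L_s(\lambda,\ell)] .
\end{equation}
Under $\Pr_t$, the event $w\in R(y_z)$ is independent of the event $v,u\in R(x_z)$. If $s<t$, this holds because the former is already determined. If $s=t$, the lanes differ, and it holds by $3$-wise independence. Now fix $z,v,w$ and write $j=j_z$. Separating the case $u=v$ and using $d(z)\le\eps2^j$, we get
\[
d(z)^4\sum_{u\in N[w]\cap A_{s-\ell}}\Pr\nolimits_t[v,u\in R(x_z)]\le\eps^416^j\big(2^{-j}+4^{-j}D(w)\big)=\eps^4\big(8^j+4^jD(w)\big).
\]
Also, $\eps2^j<2d(z)\le2D(z)$ by~\eqref{eq:lane}. So the walk $(z,v,w)$ and the lane $j$ index a term of $L_s(\lambda,\ell)$ with exactly this coefficient. This proves~\eqref{eq:load}.

\paragraph{Type 2} Suppose that a proposal $v$ for $z$ fails Test 1 at scale $k$ for the slot $(s,j_z+\lambda)\ne x_z$. Then $t-s\le k$ and $|\lambda|\le k/32$. By Claim~\ref{clm:alive}, all the pairs counted in the test lie in $A_{s-k}$. Hence $v$ starts more than $2^{k-1}$ of the walks counted by $M_z(s,\lambda,k)$. The number of such proposals is thus at most $2^{1-k}M_z(s,\lambda,k)$.

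\paragraph{Type 3} Suppose that a proposal $v$ for $z$ fails Test 3 at scale $k$ for the rival $y=(s,j_z+\lambda)$. Then $\lambda\in[J]$ and $t-s<2\lambda$, so $k\le2\dist(x_z,y)<6\lambda$. By Claim~\ref{clm:alive}, some $w\in N[v]$ lies in
\[
P_{32k}(y)\subseteq R(y)\cap A_{s-16k}\subseteq R(y)\cap A_{s-96\lambda}.
\]
So $M_z(s,\lambda,96\lambda)$ counts the walk $(v,w,v)$, and it bounds the number of such proposals.

\medskip
Combining the two types with~\eqref{eq:load}, we find that $\E_t[\Loss_2+\Loss_3]$ is at most
\[
\sum_{s=1}^{t}\E_t\Bigg[\sum_{\substack{\text{scales }k<K\\ k\ge t-s}}\ \sum_{|\lambda|\le k/32}2^{1-k}L_s(\lambda,k)+\sum_{\substack{\lambda\in[J]\\ 2\lambda>t-s}}L_s(\lambda,96\lambda)\Bigg].
\]
We have $1\le\theta^{t-s}\theta^{-k}$ in the first inner sum and $1\le\theta^{t-s}\theta^{-2\lambda}$ in the second. The bracket is therefore at most $\theta^{t-s}B_s$.
\end{proof}

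\begin{claim}\label{clm:debt}
$\E_t[B_t]\le18\eps^2H_t$.
\end{claim}
\begin{proof}
Fix $\lambda$ and $\ell\ge1$, and let $D=d_{t-\ell}$. In $L_t(\lambda,\ell)$, only the indicators depend on $\sigma_t$, and the one for lane $j+\lambda$ has mean $2^{-j-\lambda}$. Over the lanes with $2^j<2D(z)/\eps$, the geometric sums satisfy $\sum_j4^j\le\frac{16}{3}D(z)^2/\eps^2$ and $\sum_j2^j\le4D(z)/\eps$. By Claim~\ref{clm:walks},
\[
\E_t[L_t(\lambda,\ell)]\le2^{-\lambda}\sum_{(z,v,w)\text{ walk in }A_{t-\ell}}\Big(\tfrac{16}{3}\eps^2D(z)^2+4\eps^3D(z)D(w)\Big)\le6\eps^2\,2^{-\lambda}\,\Phi_{t-\ell}.
\]
We substitute this into the definition of $B_t$, using $\theta^{98}\ge1-98/256>1/2$.

In the first sum, scale $k$ has at most $k/16+1\le2^{k/8}$ values of $\lambda$, each with $2^{-\lambda}\le2^{k/32}$. So the coefficient of $6\eps^2\Phi_{t-k}$ is at most $2\cdot2^{-k/2}\theta^{-k}\le2\theta^k$. In the second sum, the coefficient of $6\eps^2\Phi_{t-96\lambda}$ is $2^{-\lambda}\theta^{-2\lambda}\le\theta^{96\lambda}$. The two sums thus contribute at most $12\eps^2H_t$ and $6\eps^2H_t$.
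\end{proof}

\subsubsection{Proof of the Main Statement}
Let $\alpha=2^9$ and $\beta=\eps/16$, and define the potential
\[
\Psi_t=\Phi_t+\alpha S_t+\beta H_t .
\]
It depends only on $\sigma_1,\dots,\sigma_t$. We have $\Psi_0\le2n^5$, and $\Psi_T<1$ implies $A_T=\emptyset$.

\begin{lemma}\label{lem:drop}
For every round $t$ and all $\sigma_1,\dots,\sigma_{t-1}$, we have $\E_t[\Psi_t]\le(1-\eps/8)\,\Psi_{t-1}$.
\end{lemma}
\begin{proof}
Note that $H_t$ does not depend on $\sigma_t$. Claims~\ref{clm:gain}--\ref{clm:debt} give
\[
\E_t[\Phi_t]\le(1-\eps/4)\Phi_{t-1}+8\eps^2H_t+\E_t[S_t],\qquad \E_t[S_t]\le\theta S_{t-1}+18\eps^2H_t .
\]
Since $8+18(1+\alpha)\le2^{14}$, it follows that
\[
\E_t[\Psi_t]\le(1-\eps/4)\Phi_{t-1}+(1+\alpha)\theta S_{t-1}+(\beta+2^{14}\eps^2)\,\theta\,(\Phi_{t-1}+H_{t-1}).
\]
Our constants satisfy $1+\alpha=(1+2^{-9})\alpha$ and $\beta+2^{14}\eps^2=(1+2^{-9})\beta$. Also, $(1+2^{-9})\theta\le1-2^{-9}$. Therefore
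\[
\E_t[\Psi_t]\le(1-\eps/4+\eps/16)\Phi_{t-1}+(1-2^{-9})(\alpha S_{t-1}+\beta H_{t-1})\le(1-\eps/8)\Psi_{t-1}.\qedhere
\]
\end{proof}

\subsection{The Complete Algorithms for MIS}\label{sec:complete}
By the choice of $T$, and since $n\ge2$,
\begin{equation}\label{eq:final}
(1-\eps/8)^T\,\Psi_0\le2n^5\cdot n^{-(c+6)}\le n^{-c}<1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
The seed is $(\sigma_1,\dots,\sigma_T)$, which has $6JT=O(\log^2n)$ bits. Using Corollary~\ref{cor:sim}, we test every vertex for membership in $A_T$, and report failure if we find a member. Otherwise we list the vertices of $I_T$, which is an MIS by Claim~\ref{clm:indep}. This takes $O(\log n)$ space and polynomial time. For a uniform seed, Lemma~\ref{lem:drop} and~\eqref{eq:final} give $\Pr[A_T\ne\emptyset]\le\E[\Psi_T]\le n^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take $c=1$. We first check that $\Psi_t$ can be computed exactly from $G$ and $\sigma_1,\dots,\sigma_t$ in $O(\log n)$ space. The terms of $H_t$ with $\ell\ge t$ sum to $256\,\theta^t\Phi_0$. With this substitution, $\Psi_t$ is a sum of polynomially many terms. Each term is a product of indicators, a constant number of degrees $d_r(\cdot)$ with $r\le t$, and powers of $2$ and $\theta$ whose exponents have absolute value $O(\log n)$. The indicators and degrees are available by Corollary~\ref{cor:sim}. Over a common denominator of the form $510^{O(\log n)}$, all terms and partial sums are integers of $O(\log n)$ bits, as required.

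We now choose the seeds in order and keep them on the work tape. In round $t$, we try all $2^{6J}=\poly(n)$ values of $\sigma_t$ and keep the first one that minimizes $\Psi_t$. By Lemma~\ref{lem:drop}, it satisfies $\Psi_t\le(1-\eps/8)\Psi_{t-1}$. So $\Psi_T<1$ by~\eqref{eq:final}, and $I_T$ is an MIS, which we output. The stored seeds take $O(\log^2n)$ bits. Everything else consists of polynomially many logspace computations, run one after another.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
(a) Take $c=1$ and a list of $n^2$ independent seeds. On a fixed graph, all of them fail with probability at most $2^{-n^2}$. There are fewer than $2^{n^2}$ graphs on $[n]$, so some list contains a successful seed for every graph. This list is the advice, and the machine uses the first seed that succeeds.

(b) The reduction builds a graph in logspace, and then decides reachability in logspace from its input and any MIS of that graph. Compose it with (a), giving advice for every graph size that it can produce.

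(c) Under the stated assumption, Klivans and van Melkebeek~\cite{KvM02} construct a generator that maps $O(\log m)$ bits to $m$ bits, is computable in $O(\log m)$ space, and fools circuits of size $m$ with error at most $1/10$. For a fixed graph, success of the algorithm of Theorem~\ref{thm:seed} is decided by a circuit of size $\poly(n)$, and it has probability at least $1/2$. So for a suitable $m=\poly(n)$, some output of the generator begins with a successful seed. We try all its inputs, recomputing the bits of the seed on demand.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
We apply the theorems to auxiliary graphs that are computable in logspace, padded with isolated vertices to have at least $n$ vertices.

For list coloring, the vertices are the pairs $(v,a)$ with $a$ in the list of $v$. Two pairs are adjacent if they share the vertex, or if they give the same color to adjacent vertices. As each list is longer than the degree, an MIS colors every vertex.

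For a family of nonempty sets of size at most $d$, an MIS of the intersection graph is a maximal disjoint subfamily. Its union is a hitting set of size at most $d$ times the optimum. The case $d=2$ gives maximal matching and vertex cover.

For approximate matching, let $p=\lceil1/\gamma\rceil$ and start from the empty matching. For $\ell=1,3,\dots,2p-1$, augment along a maximal family of vertex-disjoint augmenting paths of length $\ell$. Such a family is an MIS in a graph with $n^{O(p)}$ vertices. By Hopcroft and Karp~\cite{HK73}, in any graph, no augmenting path of length at most $\ell$ remains after the phase for $\ell$, and the final matching has at least a $p/(p+1)$ fraction of the maximum size. This composes a constant number of algorithms. In the seeded version, each phase gets its own independent seed.
\end{proof}

\end{document}
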